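\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\lc}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\subjclass[2020]{42B25, 42B20, 28A80}
\keywords{Maximal functions, nondegenerate curves, sparse domination, Assouad spectrum, decoupling.}

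\begin{document}

\title[Curves with arbitrary sets of dilations]{$L^p$ improving and sparse bounds for maximal averages over curves with arbitrary sets of dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to the boundary, the range of $L^p\to L^q$ bounds for the maximal operator generated by a nondegenerate curve in $\R^d$, $d\ge3$, and an arbitrary set of dilations in $[1,2]$. The range is given by an explicit formula which depends on the set only through its Assouad spectrum. We deduce the range of sparse bounds, again up to the boundary, for every set of dilations in $(0,\infty)$. This answers a question of Beltran, Roos and Seeger.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lacey \cite{Lac} showed that the sparse bounds for spherical maximal functions are governed by the $L^p\to L^q$ bounds for their local versions. Beltran, Roos and Seeger \cite{BRS} extended this principle to general compactly supported distributions and general sets of dilations. For a given operator it then remains to find the local bounds. They singled out this problem for curves in three and higher dimensions, asking how the range of exponents depends on the set of dilations \cite[\S7.1.1]{BRS}. We solve it here, apart from exponents on the boundary of the range.

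Let $d\ge3$ and let $\gamma$ be a smooth curve in $\R^d$ which is \emph{nondegenerate}, that is, $\det(\gamma',\dots,\gamma^{(d)})$ does not vanish. Fix a nonnegative $\chi\in C_c^\infty$, not identically zero. For a nonempty set $E\subset(0,\infty)$ put
\[
A_tf(x)=\int f(x-t\gamma(s))\chi(s)\,ds,\qquad M_Ef(x)=\sup_{t\in E}|A_tf(x)|.
\]
For continuous $f$ the supremum is unchanged if $E$ is replaced by a countable dense subset, and we make this replacement when $f$ is merely measurable.

When $E$ is a point, the $L^p\to L^q$ theory goes back to Oberlin \cite{Obe} and Christ \cite{Chr}. When $E$ is an interval, the question of $L^p$ boundedness is the analogue of Bourgain's circular maximal theorem \cite{Bou}. After work of Pramanik and Seeger \cite{PS}, the sharp range $p>d$ was obtained for $d=3$ in \cite{BGHS,KLO1} and for $d=4$ in \cite{GMO}. Local smoothing estimates cannot give this range for $d\ge5$ \cite{BH}. Following partial results in \cite{KLO2,GMO,OW}, it was recently established in all dimensions by Gan, Oh and Shin \cite{GOS}. The off-diagonal range for $E=[1,2]$ was found for circles by Schlag \cite{Sch}, and for $d=3$ by Beltran, Duncan and Hickman \cite{BDH}. For spheres, the role of the Minkowski dimension of $E$ was discovered in \cite{SWW}, and that of Assouad type dimensions in \cite{AHRS,RS}.

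We now recall the function that describes the answer. Let $N(E,\delta)$ be the least number of intervals of length $\delta$ covering $E$, and let $E_j=2^{-j}E\cap[1,2]$. The \emph{Legendre--Assouad function} of $E$ (see \cite{BRS2,BRRS}) is
\[
\nu^\sharp(a)=\limsup_{\delta\to0}\frac{\log\,\sup_{j\in\Z}\sup_{\delta\le|I|\le1}|I|^{-a}N(E_j\cap I,\delta)}{\log(1/\delta)},\qquad a\in\R,
\]
where $I$ runs over intervals. Put $\beta=\nu^\sharp(0)$. The function $\nu^\sharp$ is convex and equals $\beta$ for $a\le0$. It satisfies $\max(a,\beta)\le\nu^\sharp(a)\le\max(a,1)$. If $E\subset[1,2]$, then $\beta$ is the upper Minkowski dimension of $E$, and $\nu^\sharp$ is determined by the Assouad spectrum of $E$ \cite{BRRS}.

\subsection{The main result}
Let $\cT(E)$ consist of $(0,0)$ and all pairs $(1/p,1/q)$ with $1\le p\le q<\infty$ for which
\begin{align}
\frac dp-\frac{d-1-\beta}q&\le1,\label{cond1}\\
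\frac1q\,\nu^\sharp\Big(\frac qd-1+\frac{d-3}2\Big(\frac qp-1\Big)\Big)+\frac{d+1}2\Big(\frac1p-\frac1q\Big)&\le\frac1d.\label{cond2}
\end{align}
This is a compact convex set with nonempty interior. It meets the diagonal in the segment $p\ge p_E:=\max(1+\beta,d\beta)$.

\begin{thm}\label{main}
Let $d\ge3$ and let $E\subset[1,2]$ be nonempty. Then $\cT(E)$ is the closure of the set of $(1/p,1/q)$ for which $M_E:L^p(\R^d)\to L^q(\R^d)$ is bounded. Boundedness holds at every interior point of $\cT(E)$, and also for $p=q>p_E$.
\end{thm}

\begin{remarks}
(i) For $d=3$ the two conditions read
\[
\frac3p-\frac{2-\beta}q\le1,\qquad \frac1q\,\nu^\sharp\Big(\frac q3-1\Big)+\frac2p-\frac2q\le\frac13 .
\]
The set $E=\{1+1/n:n\ge1\}$ gives the quadrilateral with vertices $(0,0)$, $(\frac23,\frac23)$, $(\frac5{12},\frac13)$, $(\frac14,\frac16)$. The middle half Cantor set has the same Minkowski dimension, and gives the larger triangle with vertices $(0,0)$, $(\frac23,\frac23)$, $(\frac13,\frac29)$. Since $\nu^\sharp$ can be strictly convex on $[0,1]$ \cite{BRRS}, the region need not be a polygon.

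(ii) For $E=[1,2]$ one gets the triangle with vertices $(0,0)$, $(\frac1d,\frac1d)$ and $(\frac2{3d-1},\frac{2(d-1)}{d(3d-1)})$. Its diagonal side is the theorem of \cite{GOS}, and the case $d=3$ is the theorem of \cite{BDH}. Neither result is used below.

(iii) We make no claim about the remaining boundary points of $\cT(E)$.
\end{remarks}

\subsection{An application to sparse domination}
A family $\mathfrak S$ of cubes is sparse if its members contain pairwise disjoint subsets of at least half their measure. Write $\langle f\rangle_{Q,p}=(|Q|^{-1}\int_Q|f|^p)^{1/p}$. A \emph{sparse $(p,q')$ bound} for $M_E$ is the inequality
\[
\int M_Ef_1\,|f_2|\,dx\le C\sup_{\mathfrak S\text{ sparse}}\sum_{Q\in\mathfrak S}|Q|\langle f_1\rangle_{Q,p}\langle f_2\rangle_{Q,q'}
\]
for compactly supported simple functions $f_1,f_2$.

\begin{thm}\label{sparse}
Let $d\ge3$, let $E\subset(0,\infty)$ be nonempty, and suppose that $\gamma\ne0$ on $\supp\chi$. Let $1<p<q<\infty$. Then $M_E$ has a sparse $(p,q')$ bound if $(1/p,1/q)$ is an interior point of $\cT(E)$, and has none if $(1/p,1/q)\notin\cT(E)$.
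\end{thm}

Weighted inequalities for $M_E$ follow from this by \cite{BFP}.

\subsection{The method}
We write a frequency localized piece of $A_tf(x)$ as a sum of wave packets in $(x,t)$. The sum of their absolute values is dominated by a positive operator of the kind we are trying to bound. This allows us to absorb the region where the packets cancel, and to count only points where they add up almost without cancellation. At such points refined decoupling gives two counting estimates, one in space-time and one at a fixed time.

For general $E$ in low dimensions we need a third estimate. It says that a small family of packets cannot focus at two distant times, and it is proved by counting paths in a graph. The three estimates are applied in different ranges of angular scales, chosen according to $(p,q)$.

Several ideas are borrowed. Decompositions according to the sizes of the derivatives of the phase appear in \cite{BGHS,KLO2,GGW,GMO}. Lemma \ref{wdec} is a form of the refined decoupling of \cite{GIOW}; see \cite{CLPY} for curves. The absorption of high multiplicities is related to the recursive treatment of bad wave packets in \cite{GGGHMW}. In \S\ref{sec:two} we use Bourgain's selection of bushes \cite{Bou2}, Wolff's two-ends argument \cite{Wol}, path counting as in Christ's method of refinements \cite{Chr}, and a variant of the uniqueness property for sums of points on a curve in \cite{GGPRY}.

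Besides classical facts, the proof of Theorem \ref{main} quotes two results: the decoupling theorem of \cite{BDG}, and local smoothing for one large exponent \cite{KLO2}.

\subsection{Structure of the paper and notation}
The necessary conditions are in \S\ref{sec:nec} and the decompositions in \S\ref{sec:dec}. In \S\ref{sec:main} we derive Theorem \ref{main} from Proposition \ref{key}. That proposition is proved in \S\ref{sec:key}, after the geometric preparations in \S\ref{sec:two}. Theorem \ref{sparse} is proved in \S\ref{sec:sparse}.

Throughout, $e_j=j(j-1)/2$ and
\[
r=\frac qp=1+\omega,\qquad\kappa=\frac qd-\frac{d+1}2\,\omega,\qquad\phi=1-(d-1)\omega,\qquad\phi^*=q-1-d\omega .
\]
In this notation \eqref{cond1} and \eqref{cond2} become
\begin{equation}\label{cond}
\beta\le\phi^*,\qquad\nu^\sharp(\kappa-\phi)\le\kappa .
\end{equation}
The second inequality implies $\phi\ge0$ and $\kappa\ge\beta$.

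\section{Necessary conditions}\label{sec:nec}

\begin{prop}\label{nec}
If $\sup_j\|M_{E_j}\|_{L^p\to L^q}<\infty$, then $(1/p,1/q)\in\cT(E)$.
\end{prop}

\begin{proof}
Translation invariance gives $p\le q$. Let $\mathbf n(s)$ be a smooth unit vector orthogonal to $\gamma'(s),\dots,\gamma^{(d-1)}(s)$. The function $\mathbf n\cdot\gamma$ does not vanish identically on any interval. Otherwise differentiation would give $\mathbf n^{(i)}\cdot\gamma^{(l)}=0$ for $i+l<d$, and $\mathbf n^{(i)}\cdot\gamma^{(d-i)}=\pm\mathbf n\cdot\gamma^{(d)}\neq0$. The matrix $(\mathbf n^{(i)}\cdot\gamma^{(l)})_{0\le i,l\le d}$ would then have rank $d+1$, which is impossible. Fix $s_0$ with $\chi(s_0)>0$ and $\mathbf n(s_0)\cdot\gamma(s_0)\ne0$.

First let $f$ be the indicator of a ball of radius $C\delta$ about $0$. For a small fixed interval $I_0$ about $s_0$, we have $A_tf\gtrsim\delta$ on the $\delta$-neighborhood of $t\gamma(I_0)$. Moreover $(s,t)\mapsto t\gamma(s)$ is bi-Lipschitz on $I_0\times[1,2]$. For $q<\infty$ it follows that $\delta^{q+d-1}N(E_j,\delta)\lc\delta^{dr}$, and hence $\beta\le\phi^*$.

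Next let $I\subset[1,2]$, $t_0\in I$ and $\delta\le|I|$. Put $\ell=(\delta/|I|)^{1/d}$ and
\[
Q=\Big\{\sum_{i=1}^du_i\ell^i\gamma^{(i)}(s_0):|u_i|\le1\Big\}.
\]
For $|s-s_0|\le c\ell$, both $\gamma(s)-\gamma(s_0)$ and $\ell\gamma'(s)$ lie in $CQ$. Let $f$ be the indicator of
\[
\{t_0(\gamma(s_0)-\gamma(s)):|s-s_0|\le c\ell\}+C'|I|Q .
\]
This set has measure $O(|I|^{d-1}|Q|)$. For $t\in I$ we have $A_tf\gtrsim\ell$ on $t\gamma(s_0)+|I|Q$. This already excludes $p<q=\infty$. These boxes have thickness $O(\delta)$ in the direction $\mathbf n(s_0)$, so they have bounded overlap when $t$ runs over a $\delta$-separated set. Thus
\[
\ell^qN(E_j\cap I,\delta)|I|^d|Q|\lc(|I|^{d-1}|Q|)^r .
\]
Since $|Q|\approx\ell^{d(d+1)/2}$, this says $N(E_j\cap I,\delta)\lc|I|^{\kappa-\phi}\delta^{-\kappa}$. Hence $\nu^\sharp(\kappa-\phi)\le\kappa$.
\end{proof}

\section{Frequency decomposition and wave packets}\label{sec:dec}

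For the upper bounds we may split $\chi$ and reparametrize, so that the parameter interval is $[0,1]$ and $\gamma([0,1])$ is a short arc. We may then assume the following property.

\smallskip
$(\ast)$ For $m=2,3$ there is an $m$-dimensional subspace $\Xi_m\subset\R^d$ such that, if $\xi\in\Xi_m$ is a unit vector and $\xi\cdot\gamma'$ has $m-1$ distinct zeros, then $|\xi\cdot\gamma^{(m)}|\approx1$ everywhere.
\smallskip

Indeed, let $\Xi_m$ be the annihilator of $\gamma^{(m+1)},\dots,\gamma^{(d)}$ at one point of the arc. Before reparametrization, Rolle's theorem shows that $\xi\cdot\gamma^{(j)}$ is small on the short arc for $1\le j<m$. Nondegeneracy then forces $|\xi\cdot\gamma^{(m)}|\approx1$.

\subsection{A partition of unity}
A \emph{profile} is a sequence $L$ of powers of two, $1=L_0\le L_1\le\dots\le L_d$, for which the ratios $\rho_j=L_{j-1}/L_j$ are nondecreasing. We put $L_j=L_d$ for $j>d$, so that $\rho_{d+1}=1$. With $N_m=\rho_{m+1}/\rho_m$ we have
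\begin{equation}\label{LN}
L_j=\prod_{m=1}^dN_m^{\min(j,m)} .
\end{equation}
Call $m\in\{1,\dots,d\}$ a \emph{corner} if $N_m>1$.

\begin{lem}\label{partition}
There is a smooth partition of unity $\{\upsilon_L\}$ on $\R^d$, indexed by profiles, with $|\partial^\iota\upsilon_L|\lc_\iota\prod_jL_j^{-\iota_j}$. On $\supp\upsilon_L$ one has $|y_j|\le2L_j$ for all $j$, and $|y_m|\ge2^{-d-1}L_m$ at all corners. If $L'$ is a profile and $\supp\upsilon_L$ contains a point with $|y_j|\le2L'_j$ for all $j$, then $L_j\lc L_j'$ for all $j$.
\end{lem}

\begin{proof}
Given $y$, take the least nondecreasing log-concave majorant of $(1,|y_1|,\dots,|y_d|)$. By minimality it equals $|y_m|$ at its corners. Rounding its ratios down to powers of two gives a profile with $|y_j|\le L_j$ for all $j$, and $|y_m|\ge2^{-d}L_m$ at the corners.

Let $0\le\upsilon\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
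\[
\widetilde\upsilon_L(y)=\prod_j\upsilon(y_j/L_j)\prod_{m\text{ corner}}\big(1-\upsilon(2^{d+1}y_m/L_m)\big).
\]
Then $\sum_L\widetilde\upsilon_L\ge1$. The last assertion of the lemma holds for $\widetilde\upsilon_L$ at the corners of $L$. It extends to all $j$, because $\log L_j$ is affine between corners and constant after the last one, while $\log L'_j$ is concave and nondecreasing. In particular, two supports meet only if the profiles are comparable. Now divide by the sum.
\end{proof}

Fix $D>d$ and a small $\eps>0$. For a profile $L$ put $R=L_d$, let $K$ be a power of two with $K\approx R^{\eps^2}$, and put $\eta=K^{-d}$.

\emph{Convention.} Exponents denoted by $C$ may depend on $d,p,q,D$ but not on $\eps$. Implicit constants may also depend on $\eps,\gamma,\chi$. We take $R$ so large that such constants and fixed powers of $\log R$ are much smaller than $K$. A quantity is \emph{negligible} if it is $O(R^{-n})$ for every $n$.

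Fix $y^\circ\in\supp\upsilon_L$. A smooth function $b$ is \emph{adapted} to $(L,y^\circ)$ if it is supported where $|y_j-y^\circ_j|\le\eta L_j$ for all $j$, and $|\partial^\iota b|\le\prod_j(\eta L_j)^{-\iota_j}$ for $|\iota|\le n_0$. Here $n_0$ is large in terms of $d,\eps,D$. Put
\[
b_s(\xi)=b(\xi\cdot\gamma'(s),\dots,\xi\cdot\gamma^{(d)}(s)),
\]
and denote by $b_s(\mathrm D)$ the corresponding Fourier multiplier operator. Let $k_s^{L,D}$ be the density of the image of $(1+|u|)^{-D}du$ under $u\mapsto\sum_{j=1}^du_j\gamma^{(j)}(s)/L_j$. The kernel of $b_s(\mathrm D)$ has $L^1$ norm $O(1)$ and is bounded by $K^Ck^{L,D}_s$.

\begin{lem}\label{symbol}
Let $b$ be adapted to $(L,y^\circ)$.

(i) If $N_1>K^{d+1}$, then $|\int e^{-it\xi\cdot\gamma(s)}b_s(\xi)\chi(s)\,ds|\lc R^{-d}$ for $1\le t\le2$.

(ii) For $2\le u<\infty$ one has $\int_0^1\|b_s(\mathrm D)f\|_u^u\,ds\lc\rho_2\|f\|_u^u$.
\end{lem}

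\begin{proof}
Write $y_j(s)=\xi\cdot\gamma^{(j)}(s)$. On the support of $b_s$ we have $|\xi|\approx R$, and $|\partial_s^ly_j|\lc L_{j+l}\le\rho_2^{-l}L_j$ for $j\ge1$. In (i) we also have $|y_1|\approx L_1$. Each integration by parts therefore gains a factor $(\eta\rho_2L_1)^{-1}=(\eta N_1)^{-1}\le K^{-1}$.

By interpolation between $L^2$ and $L^\infty$, (ii) follows if $|\{s:b_s(\xi)\ne0\}|\lc\rho_2$ for each $\xi$. We may assume $\rho_2<1$. Let $m$ be the first corner with $m\ge2$, so that $\rho_m=\rho_2$, and let $m'$ be the last corner. On the set in question $|y_{m'}|\gtrsim|\xi|$, so the set is covered by $O(1)$ intervals on which $y_{m'}\neq0$. By Rolle's theorem these split into $O(1)$ intervals on which $y_{m-1}$ is monotone. On the set we have $|y_{m-1}|\lc L_{m-1}$ and $|y_{m-1}'|\gtrsim L_m$. Its measure is therefore $O(\rho_m)$.
\end{proof}

\subsection{Weighted decoupling}\label{sec:weights}
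For the rest of \S\ref{sec:dec} assume $N_1\le K^{d+1}$. A \emph{scale} is a dyadic number $\vr\in[\rho_2,1]$. It belongs to \emph{stage} $m$, where $2\le m\le d$, if $\rho_m\le\vr\le\rho_{m+1}$. Define
\[
L_j(\vr)=\max_{i\ge j}\vr^{i-j}L_i,\qquad\tau(\vr)=1/L_0(\vr).
\]
In stage $m$ we have
\begin{equation}\label{stage}
L_j(\vr)=\vr^{m-j}L_m\quad(j\le m),\qquad L_j(\vr)=L_j\quad(j\ge m).
\end{equation}
In particular $\tau(\rho_m)=\prod_{j<m}N_j^{-j}$ and $\tau(1)=1/R$.

Let $\Gamma(s)=(\gamma(s),1)$, so that $\Gamma,\dots,\Gamma^{(d)}$ form a basis of $\R^{d+1}$. Let $J\subset[0,1]$ be a dyadic interval of length $\vr$ with left endpoint $s_J$. For $z=(x,t)$ we use the coordinates and norm
\[
z=\sum_{j=0}^du_j\frac{\Gamma^{(j)}(s_J)}{L_j(\vr)},\qquad|z|_J=\sum_j|u_j|.
\]
Note that $t=u_0\tau(\vr)$. With $y_0^\circ=0$, put
\[
\Omega_J=\big\{\zeta\in\R^{d+1}:|\zeta\cdot\Gamma^{(j)}(s_J)-y_j^\circ|\le B\big(\eta L_j+\vr L_{j+1}(\vr)\big),\ 0\le j\le d\big\}.
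\]
The expression multiplying $B$ lies between $\eta L_j(\vr)$ and $2L_j(\vr)$, and for $j=0$ it is at least $1/\tau(\vr)$. The constant $B$ will be enlarged $O_\eps(1)$ times, by bounded factors. We suppress it in the notation.

Suppose that $|\zeta\cdot\Gamma^{(j)}(s)|\le L_j(\vr)$ for $0\le j\le d$. Then $|\zeta|\lc R$, and Taylor's formula gives
\begin{equation}\label{taylor}
|\zeta\cdot\Gamma^{(j)}(s')-\zeta\cdot\Gamma^{(j)}(s)|\lc\vr L_{j+1}(\vr)\le L_j(\vr)\qquad\text{for }|s-s'|\le\vr .
\end{equation}
Consequently, replacing $s_J$ by another point of $J$ changes $|\cdot|_J$ only by a bounded factor. For $I\subset J$ we have $|z|_I\lc|z|_J$, and $\Omega_I\subset\Omega_J$ after enlarging $B$ in the latter set.

The letter $\theta$ will denote dyadic intervals of length $\rho_2$. Suppose we are given Schwartz functions $F_\theta$ with Fourier support in $\Omega_\theta$. In the coordinates $z'=z'(u)$ associated with $\theta$, define
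\[
w_\theta(z)=\int_{\R^{d+1}}\frac{|F_\theta(z-z')|}{(1+\eta|z'|_\theta)^{D+1}}\,du,\qquad w_J=\sum_{\theta\subset J}w_\theta,\qquad w=w_{[0,1]} .
\]
Intervals with $w_J\equiv0$ are ignored. The Fourier support gives $|F_\theta|\lc w_\theta$, and
\begin{equation}\label{tempered}
w_I(z+z')\lc(1+\eta|z'|_J)^{D+1}w_I(z)\qquad\text{for }I\subset J .
\end{equation}

We use the decoupling theorem of \cite{BDG} in the following form (see \cite{GLYZ}). Let $\mathfrak m(\sigma)=(\sigma,\dots,\sigma^n)$. For $\sigma\in K^{-1}\Z\cap[0,1)$, let $f_\sigma$ have Fourier support in
\[
\Big\{\mathfrak m(\sigma)+\sum_{l=1}^nv_l\mathfrak m^{(l)}(\sigma):|v_l|\lc K^{-l}\Big\}.
\]
Then $\|\sum f_\sigma\|^2_{n(n+1)}\lc_\delta K^{\delta}\sum\|f_\sigma\|_{n(n+1)}^2$ for every $\delta>0$. By Fubini's theorem the same holds for the preimages of these boxes under a surjective linear map.

\begin{lem}\label{wdec}
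Let $\vr\le\vr'$ belong to stage $m$ and let $|J|=\vr'$. Let $G_J=\sum_IG_I$, where $I\subset J$, $|I|=\vr$, and $G_I$ has Fourier support in $\Omega_I$. With $e=e_{m+1}$,
\[
\int|G_J|^{2e}w_J^{1-e}\le K^C\sum_I\int|G_I|^{2e}w_I^{1-e}.
\]
The same inequality holds with $e=e_m$ if the integrals are taken over a hyperplane $\R^d\times\{t\}$.
\end{lem}

\begin{proof}
Since $w_I\le w_J$, H\"older's inequality gives the estimate with the constant $(\vr'/\vr)^{2e}$. We use this for the scales within a factor $K^{d+1}$ of the ends of $[\vr,\vr']$. The rest of the range is divided into $O(\eps^{-2})$ steps of ratio $K$. It thus suffices to obtain the constant $O(K^{e\eps^2})$ when $\vr=\vr'/K$ and $\vr'\le\eta\rho_{m+1}$. In this case $m$ is a corner, so $|y^\circ_m|\approx L_m$.

Write $\Phi(s)=\zeta\cdot\Gamma(s)$ and consider the linear map
\[
\Pi\zeta=\Big(\frac{i!\,\Phi^{(m-i)}(s_J)}{y_m^\circ(-\vr')^i}\Big)_{i=1}^m .
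\]
Let $\zeta\in\Omega_I$ and $s_I=s_J+\vr'\sigma$. The numbers $v_l=\Phi^{(m-l)}(s_I)/(y^\circ_m(-\vr')^l)$ satisfy $v_0=1+O(\eta)$, and $|v_l|\lc K^{-l}$ for $1\le l\le m$. On $J$ we have $\vr'|\Phi^{(m+1)}|\lc\vr'L_{m+1}\le\eta L_m$. Taylor expansion about $s_I$ gives, with $n=m$,
\[
\Pi\zeta=\mathfrak m(\sigma)+\sum_{l=1}^mv_l\mathfrak m^{(l)}(\sigma)+O(\eta).
\]
As $\eta\le K^{-m}$, this point lies in a decoupling box.

Let $\psi(z)=\psi_0(\eta u)$ in the coordinates of $J$, where $\psi_0$ is a Schwartz function with $\psi_0(0)=1$ and compact Fourier support. Multiplication by a translate of $\psi$ moves $\Pi\zeta$ by $O(\eta)$. Decoupling, followed by H\"older's inequality with the numbers $w_I(v)$, gives for every $v\in\R^{d+1}$
\[
\|\psi(\cdot-v)G_J\|_{2e}^{2e}\lc K^{e\eps^2}w_J(v)^{e-1}\sum_Iw_I(v)^{1-e}\|\psi(\cdot-v)G_I\|_{2e}^{2e}.
\]
Divide by $w_J(v)^{e-1}$, integrate in $v$, and use \eqref{tempered}.

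The first $m-1$ components of $\Pi\zeta$ depend only on the spatial frequency. So the same argument applies at a fixed time, with $n=m-1$ and $v\in\R^d\times\{t\}$.
\end{proof}

\subsection{Wave packets}
A \emph{packet} of scale $\vr$ is a pair $V=(J_V,z_V)$, where $|J_V|=\vr$ and the point $z_V=(x_V,t_V)$ has coordinates $u\in K^{-1}\Z^{d+1}$ with respect to $J_V$. Put
\[
w_V=w_{J_V}(z_V),\qquad V^*=\{z:|z-z_V|_{J_V}\le K^{d+1}\}.
\]
A point lies in at most $K^C$ of the sets $V^*$ with a given $J_V$.

Suppose $G_J$ has Fourier support in $\Omega_J$. Expand $\widehat{G_J}$ in a Fourier series and multiply by a bump function equal to $1$ on $\Omega_J$. This gives
\begin{equation}\label{expand}
G_J=\sum_{V:J_V=J}G_J(z_V)\varphi_V,\qquad|\varphi_V(z)|\lc_n(1+\eta|z-z_V|_J)^{-n}.
\end{equation}
Here $\varphi_V$ has Fourier support in $\Omega_J$, with $B$ doubled. It is negligible outside $V^*$.

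\begin{lem}\label{count}
Let $\vr\le\vr'=N\vr$ belong to stage $m$, and let $R^{-C}\le A,A'\le R^C$. Let $\cV$ be a finite family of packets of scale $\vr$ with $w_V\ge W$. Let $|c_V|\le2A$ and put $G_J=\sum_{V\in\cV,\,J_V\subset J}c_V\varphi_V$. Let $\cU$ be a nonempty family of packets of scale $\vr'$ with
\[
|G_{J_U}(z_U)|\ge A',\qquad w_U\le2W'.
\]
Then
\begin{equation}\label{simple}
A'\le K^CNA,\qquad W\le K^CW',\qquad A'/W'\le K^CA/W,
\end{equation}
and, with $e=e_{m+1}$,
\begin{equation}\label{counting}
\#\cU\le K^CN^e(A/A')^{2e}(W'/W)^{e-1}\,\#\cV .
\end{equation}
If $t_U=t$ for all $U\in\cU$, then \eqref{counting} holds with $e=e_m$, and only the $V$ with $|t_V-t|\le K^{d+1}\tau(\vr)$ need be counted.
\end{lem}

\begin{proof}
For each $I$ we have $\sum_{J_V=I}|\varphi_V|\le K^C$, which gives the first inequality in \eqref{simple}. Each $z_U$ lies in some $V^*$ with $J_V\subset J_U$, and \eqref{tempered} gives the second. The third follows from $|c_V|\le2(A/W)w_V$ and $\sum_{J_V=I}w_V|\varphi_V|\le K^Cw_I$.

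Let $v(\vr)=\prod_{j=0}^dL_j(\vr)^{-1}$. Reproduce $G_J$ by convolution with a kernel bounded by $C_nv(\vr')^{-1}(1+|z|_J)^{-n}$. By H\"older's inequality and \eqref{tempered},
\[
v(\vr')\sum_{J_U=J}|G_J(z_U)|^{2e}w_U^{1-e}\le K^C\int|G_J|^{2e}w_J^{1-e}.
\]
In the same way, \eqref{expand} gives for $|I|=\vr$
\[
\int|G_I|^{2e}w_I^{1-e}\le K^Cv(\vr)\sum_{J_V=I}|c_V|^{2e}w_V^{1-e}.
\]
By \eqref{stage}, $v(\vr)/v(\vr')=N^{e_{m+1}}$. So \eqref{counting} follows from Lemma \ref{wdec}.

At a fixed time, first remove the packets that are negligible at that time, and then argue on the hyperplane. The factor $j=0$ is now absent from $v$, and the ratio of volumes is $N^{e_m}$.
\end{proof}

We call a finite sum $\sum_{V\in\cV}c_V\varphi_V$ over packets of one scale an \emph{$(A,W)$-sum} if $A\le|c_V|<2A$ and $W\le w_V<2W$ for all $V\in\cV$. Whenever we use \eqref{expand}, the coefficients and weights will be at most $R^C$, and $|c_V|\le R^Cw_V$ by \eqref{simple}. Coefficients smaller than a large negative power of $R$ can be discarded. What remains splits into $O(\log^2R)$ such sums.

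\section{Proof of the main result}\label{sec:main}

\subsection{An estimate with a positive remainder}
Fix a large ball $\B\subset\R^d$ centered at the origin.

\begin{prop}\label{key}
Let $1\le p\le q<\infty$ with $\kappa\ge0$. Consider either of the following cases.
\begin{itemize}
\item[(A)] $a=0$ and $\kappa_*=\min(\kappa,\phi)$.
\item[(B)] $0\le\phi<\kappa\le1$, $a=\kappa-\phi$ and $\kappa_*=\kappa$.
\end{itemize}
There is $C_0=C_0(d,p,q)$ such that the following holds. Let $F=\sum_\theta F_\theta$ and $w$ be as in \S\ref{sec:weights}. Let $E\subset[0,2]$, let $t:\B\to E$ be measurable, and let $\mu$ be the image of Lebesgue measure on $\B$ under $x\mapsto(x,t(x))$. Put
\[
\cE=\sup_{|I|\ge1/R}|I|^{-a}N(E\cap I,1/R).
\]
Then, for all $\Lambda\ge1$,
\[
\|F\|_{L^q(\mu)}\lc R^{C\eps}\Big[\Lambda^{C_0}(\cE R^{-\kappa_*})^{1/q}\rho_2^{-1}\Big(\sum_\theta\|F_\theta\|_p^p\Big)^{1/p}+\Lambda^{-1}\|w\|_{L^q(\mu)}\Big].
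\]
\end{prop}

It matters that $C_0$ is independent of $D$ and $\eps$. We assume the proposition for the rest of this section.

\subsection{Absorbing the remainder}
Let $E\subset(0,\infty)$. Let $\cT_*$ be the set of $(1/p,1/q)\in\cT(E)$ with $\kappa\le1$ for which either $2\le p\le q<\infty$ or $1<p\le q\le2$. Fix a point of $\cT_*$.

For a measurable function $t:\B\to E_j$ and a profile $L$, define the positive operator
\[
P^{L,D}f(x)=\int(k_s^{L,D}*f)(x-t(x)\gamma(s))\chi(s)\,ds .
\]
In this subsection operator norms are taken from $L^p(\B)$ to $L^q(\B)$. Let $\mathbf H(\sigma)$ be the statement that, for some $D>d$, one has $\|P^{L,D}\|\lc L_d^\sigma$ uniformly in $L$, $j$ and $t(\cdot)$. Since $k_s^{L,D}\lc L_d^d$, the statement $\mathbf H(d)$ is true.

\begin{claim}\label{boot}
There is $\alpha<1$, depending only on $d,p,q$, such that for $\sigma>0$ the statement $\mathbf H(\sigma)$ implies $\mathbf H(\sigma')$ for all $\sigma'>\alpha\sigma$.
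\end{claim}

\begin{proof}
Take $D$ from $\mathbf H(\sigma)$, and then take $\eps$ small. For a symbol $b$ put
\[
T[b]f(x)=\int[b_s(\mathrm D)f](x-t(x)\gamma(s))\chi(s)\,ds .
\]
We first show that if $b$ is adapted to $(L,y^\circ)$, then
\begin{equation}\label{piece}
\|T[b]\|\lc R^{\alpha\sigma+C\eps}.
\end{equation}
This is trivial for bounded $R$, and it follows from Lemma \ref{symbol}(i) if $N_1>K^{d+1}$. So assume $N_1\le K^{d+1}$.

Let $\psi$ be a Schwartz function with $\psi\ge1$ on $[0,2]$ and Fourier support in $[-1,1]$. For a family of compactly supported finite measures $h_s$, put
\[
F_\theta(x,t)=\psi(t)\int_\theta[b_s(\mathrm D)h_s](x-t\gamma(s))\chi(s)\,ds .
\]
By \eqref{taylor}, the Fourier support of $F_\theta$ lies in $\Omega_\theta$. H\"older's inequality gives
\begin{equation}\label{Fp}
\sum_\theta\|F_\theta\|_u^u\lc\rho_2^{u-1}\int_0^1\|b_s(\mathrm D)h_s\|_u^u\,ds .
\end{equation}
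We also have
\begin{equation}\label{dom}
w(x,t)\le K^C\int(k_s^{L,D}*|h_s|)(x-t\gamma(s))\chi(s)\,ds .
\end{equation}
To see this, estimate the contribution of $s\in\theta$ to $w_\theta$ in the coordinates based at $s$. A function of $x-t\gamma(s)$ does not depend on $u_0$. Integrating in $u_0$ leaves the weight $K^C(1+|(u_1,\dots,u_d)|)^{-D}$. It remains to note that $L_i(\rho_2)=L_i$ for $i\ge1$, and that $k_s^{L,D}*k_s^{L,D}\lc k_s^{L,D}$.

\emph{The case $p\ge2$.} Take $h_s=f$, so that $|T[b]f(x)|\le|F(x,t(x))|$. By \eqref{Fp} and Lemma \ref{symbol}(ii), $\sum_\theta\|F_\theta\|_p^p\lc\rho_2^p\|f\|_p^p$. By \eqref{dom} and $\mathbf H(\sigma)$, $\|w\|_{L^q(\mu)}\lc K^CR^\sigma\|f\|_p$. Use case (A) of Proposition \ref{key} if $\kappa\le\phi$, and case (B) otherwise. In both cases \eqref{cond} gives $\cE\lc R^{\kappa_*+\eps}$. Thus
\begin{equation}\label{twoterms}
\|T[b]\|\lc R^{C\eps}(\Lambda^{C_0}+\Lambda^{-1}R^\sigma).
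\end{equation}

\emph{The case $q\le2$.} We estimate the adjoint. Given $g\in L^{q'}(\B)$, let $h_s$ be the image of $g(x)\,dx$ under $x\mapsto x-t(x)\gamma(s)$, and use $\bar b$ in place of $b$. Then $F(\cdot,0)=\psi(0)T[b]^*g$. By \eqref{dom}, $w(\cdot,0)\le K^C(P^{L,D})^*|g|$.

Cover $E_j$ by $O(R^{\beta+\eps})$ disjoint intervals $I$ of length $1/R$, and pick $t_I\in I$. Put
\[
g_{I,n}(x)=(R(t(x)-t_I))^n1_I(t(x))g(x).
\]
Then
\[
\widehat{h_s}(\xi)=\sum_Ie^{it_I\xi\cdot\gamma(s)}\sum_{n\ge0}\frac1{n!}\Big(\frac{i\xi\cdot\gamma(s)}R\Big)^n\widehat{g_{I,n}}(\xi).
\]
Bernstein's inequality, \eqref{Fp} and Lemma \ref{symbol}(ii) give
\[
\rho_2^{-1}\Big(\sum_\theta\|F_\theta\|_{q'}^{q'}\Big)^{1/q'}\lc\sum_I\|g_{I,0}\|_{q'}\lc R^{(\beta+\eps)/q}\|g\|_{q'} .
\]
Apply case (A) with the set $\{0\}$ and the exponents $(q',p')$. For this pair, the values of $\kappa$ and $\phi$ are $p'\kappa/q$ and $p'\phi^*/q$. Both are at least $p'\beta/q$, by \eqref{cond}. The proposition therefore supplies a factor $R^{-\beta/q}$, and we obtain \eqref{twoterms} again.

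The choice $\Lambda=R^{\sigma/(1+C_0)}$ proves \eqref{piece} with $\alpha=C_0/(1+C_0)$.

Now let $L'$ be any profile. Let $k\ge0$ be a Schwartz function with $k\ge1$ on $[-1,1]^d$ and Fourier support in that cube. For $v\in\Z^d$, let $b^v(y)$ be the Fourier transform of $k(\cdot-v)$ evaluated at $(y_i/L_i')_{i=1}^d$. Since $(1+|u|)^{-D'}\lc\sum_v(1+|v|)^{-D'}k(u-v)$, we have
\[
P^{L',D'}|f|\lc\sum_v(1+|v|)^{-D'}\,T[b^v]|f| .
\]
By Lemma \ref{partition}, $b^v\upsilon_L$ vanishes unless $L_i\lc L_i'$ for all $i$. This leaves $O(\log^d(2L_d'))$ profiles. For each of them, $b^v\upsilon_L$ is a sum of $O(\eta^{-d})$ adapted symbols, each multiplied by a constant $O((1+|v|)^{n_0})$. With $D'=n_0+d+1$, \eqref{piece} gives $\|P^{L',D'}\|\lc(L_d')^{\alpha\sigma+C\eps}$.
\end{proof}

\subsection{Proof of Theorem \ref{main} given Proposition \ref{key}}
By Claim \ref{boot}, $\mathbf H(\sigma)$ holds for every $\sigma>0$. Apply this to the profile $(1,2^k,\dots,2^k)$. It bounds the composition of $M_{E_j}$ with averaging over balls of radius $2^{-k}$. That operator is local and $p\le q$, so the bound extends from $\B$ to $\R^d$. A Schwartz kernel at scale $2^{-k}$ is dominated by a rapidly convergent sum of translates of this average. Hence
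\begin{equation}\label{loss}
\sup_j\|M_{E_j}f\|_q\lc_\sigma2^{k\sigma}\|f\|_p\qquad\text{if }\supp\widehat f\subset\{|\xi|\le2^k\}.
\end{equation}
By interpolation, \eqref{loss} holds on the convex hull of $\cT_*\cup\{(0,0)\}$.

We check that this hull is dense in $\cT(E)$. On a ray from the origin, $\omega$ and $\phi$ are constant. If $\omega,\phi\ge0$, the point of the ray with $\kappa=1$ satisfies \eqref{cond}. So only points with $\kappa\le1$ need to be considered. If $\kappa\ge\phi\ge0$, then
\[
q\ge d\phi+\tfrac{d+1}2\,d\omega\ge2(\phi+d\omega)=2r,
\]
which means $p\ge2$. The part of $\cT(E)$ where $\kappa\le\phi$ is the polygon
\[
\{\omega\ge0,\ \beta\le\kappa\le\phi,\ \beta\le\phi^*\}.
\]
Each of its vertices lies on the diagonal, or satisfies $\kappa=\phi$, or satisfies $\kappa=\phi^*=\beta$. In the last case $q=\frac{d+1}{d-1}-\beta\le2$. So all vertices lie in the closure of $\cT_*$. Thus \eqref{loss} holds in the interior of $\cT(E)$, and on the diagonal for $p>p_E$.

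By \cite{KLO2}, for $p\ge4d-2$ and $\sigma<2/p$ one has $\int_1^2\|A_tf\|_{L^p_\sigma}^p\,dt\lc\|f\|_p^p$, where $L^p_\sigma$ is the Sobolev space. Sobolev embedding in $t$ then gives, for $p=q=4d$ and some $c>0$,
\begin{equation}\label{gain}
\sup_j\|M_{E_j}f\|_q\lc2^{-ck}\|f\|_p\qquad\text{if }\supp\widehat f\subset\{|\xi|\approx2^k\},\quad k\ge0.
\end{equation}
Interpolation with \eqref{loss} yields \eqref{gain}, with $c=c(p,q)>0$, at every interior point of $\cT(E)$ and for $p_E<p=q<\infty$. Summing in $k$ gives $\sup_j\|M_{E_j}\|_{L^p\to L^q}<\infty$ for these exponents. Together with Proposition \ref{nec}, this proves the theorem. \qed

\section{Packets which focus at two times}\label{sec:two}

In this section $m\in\{2,3\}$, the scale $\vr$ belongs to stage $m$, and $\tau=\tau(\vr)$.

\subsection{An incidence estimate}
For $\delta>0$ let $\gamma_\delta(s)$ be the set of points
\[
\gamma(s)+\sum_{j=1}^dv_j\gamma^{(j)}(s),\qquad|v_j|\le\delta^{\min(j,m)}.
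\]

\begin{lem}\label{unique}
Suppose that $\sum_{i=1}^m\gamma_\delta(s_i)$ meets $\sum_{i=1}^m\gamma_\delta(s_i')$. Then each $s_i$ is within $C_1\delta$ of some $s'_l$, and conversely. Here $C_1$ depends only on $\gamma$.
\end{lem}

\begin{proof}
After doubling $\delta$ and perturbing slightly, we may assume that the $2m$ parameters are distinct. Put $S=\sum_i(1_{[0,s_i]}-1_{[0,s_i']})$. Its support is a union of $k\le m$ disjoint closed intervals. Inside each of them $S$ has constant sign and $|S|\ge1$. These intervals contain all $2m$ parameters, and each contains parameters of both kinds. Let $I$ be a longest one. We must show that $|I|\lc\delta$, and may assume $|I|\ge\delta$.

Choose a unit vector $\xi\in\Xi_m$ such that $g=\xi\cdot\gamma'$ satisfies the following $m-1$ linear conditions: the integral of $Sg$ over each of the other $k-1$ intervals is zero, and $g$ vanishes at $m-k$ endpoints of $I$. Then $g$ has distinct zeros $c_1,\dots,c_{m-1}$ outside the interior of $I$, with one in each of the other intervals. By $(\ast)$, $|g(s)|\approx\prod_i|s-c_i|$. Putting $d_i=|I|+\dist(c_i,I)$, we obtain
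\[
\Big|\xi\cdot\sum_i(\gamma(s_i)-\gamma(s_i'))\Big|=\Big|\int_ISg\Big|\gtrsim|I|\prod_id_i .
\]
On the other hand, for $y\in\gamma_\delta(s)$,
\[
|\xi\cdot(y-\gamma(s))|\lc\sum_{j=1}^{m-1}\delta^j|g^{(j-1)}(s)|+\delta^m\lc\delta\prod_i(|s-c_i|+\delta).
\]
The last product is $O(\prod_id_i)$ for every $s\in\supp S$. This is clear if $s\in I$ or $m=2$. If $m=3$ and $s$ lies in another interval, one factor is $O(|I|)$ and the other is $O(d_1+d_2)$, and $|I|(d_1+d_2)\le2d_1d_2$. Comparing the two bounds gives $|I|\lc\delta$.
\end{proof}

\begin{lem}\label{incidence}
Let $|t-t'|\ge R^{-4\eps}\tau$. Let $P\subset\R^d\times\{t\}$ and $P'\subset\R^d\times\{t'\}$ have at most $v$ points in total. Then the number of packets $V$ of scale $\vr$ for which $V^*$ meets both $P$ and $P'$ is at most $R^{C\eps}v^{1+1/m}$.
\end{lem}

\begin{proof}
For each such $V$, choose $(x,t)\in P\cap V^*$ and $(x',t')\in P'\cap V^*$. Join them by an edge with the label $s=s_{J_V}$. This defines a bipartite multigraph. By \eqref{stage},
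\[
\frac{x'-x}{t'-t}\in\gamma_\delta(s),\qquad\delta=2K^{d+1}R^{4\eps}\vr .
\]
At any vertex, at most $\Delta=R^{C\eps}$ edges have labels in a given interval of length $2C_1\delta$.

Write the number of edges as $nv$. We may assume $n\ge2m\Delta$. By successively deleting vertices of degree less than $n$, we reach a nonempty subgraph in which all degrees are at least $n$. From a fixed vertex of this subgraph there start at least $(n/2)^m$ walks of length $m$ whose labels differ pairwise by more than $C_1\delta$.

Consider two of these walks with the same endpoint, with labels $(s_i)$ and $(s_i')$. Then $\sum_i(-1)^i\gamma_\delta(s_i)$ meets $\sum_i(-1)^i\gamma_\delta(s_i')$. Move the negative terms to the opposite sides and apply Lemma \ref{unique}. Since the $s_i'$ are separated from each other, each of them lies within $C_1\delta$ of some $s_l$. So at most $(m\Delta)^m$ walks share an endpoint, and $(n/2)^m\le(m\Delta)^mv$.
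\end{proof}

\subsection{A two-ends decomposition in time}

\begin{lem}\label{ends}
Let $\cV$ be a family of $n\le R^C$ packets of scale $\vr$. Let $h>0$ and $R^{-4\eps}\tau\le\tau'\le\tau$. Let $\nu$ be a finite sum of at most $R^C$ unit point masses on $\R$, such that $\nu(I)\le\nu_0$ whenever $|I|\le4K^{d+1}\tau$. Then there are sets $Z_V\subset\R$, each a union of at most $K$ intervals of length $3\tau'$, and families $\cV(t)\subset\cV$ for $t\in\supp\nu$, with the following properties.
\begin{itemize}
\item[(i)] $\displaystyle\int\#\cV(t)\,d\nu(t)\le R^{C\eps}\nu_0\,n\,(n/h^{m+1})^{1/(m-1)}$.
\item[(ii)] For $t\in\supp\nu$ and $x\in\R^d$, at most $h$ packets $V\in\cV\setminus\cV(t)$ satisfy both $(x,t)\in V^*$ and $t\notin Z_V$.
\end{itemize}
\end{lem}

\begin{proof}
Start with $Z_V=\emptyset$ and $\cV(t)=\cV$. Call $\int\#\cV(t)\,d\nu$ the mass. We repeat the following round.

A \emph{bush} at time $t$ is a set of at least $h/K$ packets whose sets $V^*$ have a common point $(x,t)$. Replace each $\cV(t)$ by the union of a maximal collection of disjoint bushes in it. At time $t$, every point lies in $V^*$ for fewer than $h/K$ of the packets just removed. If the mass is now zero, stop.

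Otherwise choose $v$ so that $T=\{t:v\le\#\cV(t)<2v\}$ carries a fraction $\gtrsim1/\log R$ of the mass. Let $T_V=\{t\in T:V\in\cV(t)\}$ and
\[
\Sigma=\sum_V\nu(T_V)\approx v\,\nu(T).
\]
The diameter of $T_V$ is at most $2K^{d+1}\tau$. So there is an interval $I_V$ of length $\tau'$ with $\nu(T_V\cap I_V)\ge R^{-C\eps}\nu(T_V)$.

Suppose first that $\sum_V\nu(T_V\cap3I_V)\ge\Sigma/2$. Then add $3I_V$ to $Z_V$, remove $V$ from $\cV(t)$ for $t\in3I_V$, and begin a new round. This multiplies the mass by at most $1-c/\log R$. The mass is an integer bounded by $R^C$, so there are $O(\log^2R)\le K$ rounds. This gives (ii) and the assertion about $Z_V$.

In the other case, stop. For $t\in T$, the family $\cV(t)$ consists of at most $2Kv/h$ bushes. Lemma \ref{incidence}, applied to their common points, gives
\[
\#(\cV(t)\cap\cV(t'))\le R^{C\eps}(v/h)^{1+1/m}\qquad\text{for }t,t'\in T,\ |t-t'|\ge\tau'.
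\]
By the Cauchy--Schwarz inequality,
\begin{align*}
\Sigma^2&\le4n\sum_V\nu(T_V\setminus3I_V)^2\le R^{C\eps}n\sum_V\nu(T_V\setminus3I_V)\,\nu(T_V\cap I_V)\\
&\le R^{C\eps}n\,\nu(T)\min(\nu_0,\nu(T))\,(v/h)^{1+1/m}\le R^{C\eps}n\,\nu_0^{1-1/m}(\Sigma/h)^{1+1/m}.
\end{align*}
Solving for $\Sigma$ gives (i).
\end{proof}

\section{Proof of Proposition \ref{key}}\label{sec:key}

In this section $X\la Y$ means $X\lc R^{C\eps}\Lambda^{C'}Y$, where $C'$ depends only on $d,p,q$. The number of such inequalities that we combine will be bounded independently of $\eps$. Products over $j$ run over $2\le j\le d$ unless they are restricted further.

\subsection{Reduction to counting packets}
Normalize $\sum_\theta\|F_\theta\|_p^p=1$. Then $|F|,w\le R^C$ by Bernstein's inequality. Since $\cE\gtrsim1$ and $\kappa_*\le1$, the set where $|F|<1/R$ is harmless. Decompose the remaining values of $|F|$ dyadically, and use Chebyshev's inequality on the sets $\{w>\Lambda H\}$. It then suffices to prove, for $H\ge1/R$,
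\begin{equation}\label{level}
H^q\mu(S)\la\cE R^{-\kappa_*}\rho_2^{-q},\qquad S=\{|F|\ge H,\ w\le\Lambda H\}.
\end{equation}
Assume $\mu(S)>0$.

Expand $F$ at scale $\rho_2$ by \eqref{expand}. Select an $(A_2,W_2)$-sum $G^2$ with $|G^2|\ge H/K$ on a subset of $S$ of measure at least $\mu(S)/K$. Group its terms into the functions $G^2_J$ with $|J|=\rho_3$, expand these, and select again. Continue in this way up to scale $1$.

We obtain $(A_j,W_j)$-sums $G^j$ over families $\cU_j$ of scale $\rho_j$, for $2\le j\le d+1$. The coefficient of $U\in\cU_{j+1}$ is $G^j_{J_U}(z_U)$. There is a set $S'\subset S$ with $\mu(S')\ge K^{-d}\mu(S)$ on which $|G^j|\ge K^{-d}H$ for all $j$.

Every point of $S'$ lies in $U^*$ for some $U\in\cU_{d+1}$. Hence $H\le K^CA_{d+1}$ and $W_{d+1}\le K^C\Lambda H$. Also $A_2\lc W_2$. By \eqref{simple},
\begin{equation}\label{coherent}
K^{-C}\Lambda^{-1}\le A_j/W_j\le K^C\qquad(2\le j\le d+1).
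\end{equation}
This expresses the absence of cancellation. Put
\[
M_j=\frac{A_{j+1}}{A_j},\qquad Y_j=\frac{N_j}{M_j},\qquad X=\frac{\#\cU_2}{\prod M_j}.
\]
From \eqref{simple}, \eqref{coherent} and $A_{d+1}\la H\la A_2\#\cU_2$, we get
\begin{equation}\label{large}
1\la M_j,\qquad1\la Y_j,\qquad1\la X .
\end{equation}

Let $E^R$ be a maximal $1/R$-separated subset of $E$. Define a measure $\nu_j$ on $K^{-1}\tau(\rho_j)\Z$ by
\[
\nu_j(\{t\})=\#\{t'\in E^R:|t-t'|\le(d+3-j)K^{d+1}\tau(\rho_j)\}.
\]
Then $\nu_j(I)\le K^C\cE|I|^a$ for $|I|\ge\tau(\rho_j)$. For $t\in K^{-1}\tau(\rho_j)\Z$, the interval with center $t$ and radius $K^{d+1}\tau(\rho_j)$ has $\nu_{j+1}$-measure at most $K^C\nu_j(\{t\})$.

For a family $\cU$ of scale $\rho_j$ write $\|\cU\|=\sum_{U\in\cU}\nu_j(\{t_U\})$. At scale $1$ we have $\mu(U^*)\le K^CR^{-d}\nu_{d+1}(\{t_U\})$. Therefore
\[
\mu(S)\la R^{-d}\|\cU_{d+1}\|.
\]
Moreover $H\la A_2\prod M_j$. By \eqref{LN} and the Fourier support of $F_\theta$,
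\[
A_2^p\,\#\cU_2\la L_1\cdots L_d=R^d\prod N_j^{-e_j}.
\]
Finally $\rho_2^{-1}=\prod N_j$, and $R=N_1\prod N_j^j$ with $N_1\le K^C$. Together these give
\[
H^q\mu(S)R^{\kappa_*}\rho_2^q\la\|\cU_{d+1}\|\,X^{-r}\prod M_j^{q-r}N_j^{jd\omega+j\kappa_*-re_j-q}.
\]
Substitute $N_j=M_jY_j$ and $d\omega=r-\phi$. We see that \eqref{level} follows from
\begin{equation}\label{goal}
\|\cU_{d+1}\|\la\cE X^r\prod M_j^{h_j}Y_j^{e_j+g_j},
\end{equation}
where
\[
h_j=re_{j-1}+j(\phi-\kappa_*),\qquad g_j=q+\omega e_j-jd\omega-j\kappa_* .
\]
The assumption $\kappa\ge0$ means $q\ge d(d+1)\omega/2$, and so
\begin{equation}\label{gpos}
g_j=j(\kappa-\kappa_*)+(d-j)\Big(\frac qd-\frac{j\omega}2\Big)\ge0\qquad(2\le j\le d).
\end{equation}

By \eqref{coherent}, the space-time and fixed-time parts of Lemma \ref{count} give
\begin{align}
\#\cU_{j+1}&\la M_j^{-1}Y_j^{e_{j+1}}\,\#\cU_j,\label{ST}\\
\|\cU_{j+1}\|&\la M_j^{-1}Y_j^{e_j}\,\|\cU_j\|.\label{FT}
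\end{align}
In case (A) we use \eqref{FT} for every $j$, together with $\|\cU_2\|\la\cE\#\cU_2$. This gives $\|\cU_{d+1}\|\la\cE X\prod Y_j^{e_j}$. Since $h_j\ge0$ in this case, \eqref{goal} follows from \eqref{large} and \eqref{gpos}.

From now on we are in case (B), where
\begin{equation}\label{range}
0<a\le(d-1)\omega\le1 .
\end{equation}

\subsection{The transitional stage}
We shall use \eqref{ST} in the stages below some $m$, and \eqref{FT} in those above it. In stage $m$ itself we use the following estimate.

\begin{lem}\label{transition}
Suppose that either $(\vt,\lambda)=(1,0)$, or that
\[
m\in\{2,3\},\qquad\vt,\lambda\ge0,\qquad\vt+(m-1)\lambda\le1,\qquad\lambda\le(1-\vt)a .
\]
Then
\[
\|\cU_{m+1}\|\la\cE\,\tau(\rho_m)^a\Big(\frac{\#\cU_m}{M_m}\Big)^{1+\lambda}M_m^{-m(\lambda+\vt a)}\,Y_m^{e_m+m\vt(1-a)}.
\]
\end{lem}

\begin{proof}
For $(\vt,\lambda)=(1,0)$ this follows from \eqref{ST} and $\tau(\rho_{m+1})=N_m^{-m}\tau(\rho_m)$. So consider the second alternative. Write $A=A_{m+1}$ and $\nu=\nu_{m+1}$. Discard the $U\in\cU_{m+1}$ with $\nu(\{t_U\})=0$, and assume that some remain.

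Let $K_1\approx R^\eps$ be a power of two. Put $\vr_i=K_1^i\rho_m$ and $\tau_i=\tau(\vr_i)$. We construct $(A^{(i)},W^{(i)})$-sums $G^{(i)}$ over families $\cV_i$ of scale $\vr_i$, and subfamilies $\cU^{(i)}\subset\cU_{m+1}$, such that
\begin{equation}\label{state}
\|\cU^{(i)}\|\ge K^{-i}\|\cU_{m+1}\|,\qquad|G^{(i)}_{J_U}(z_U)|\ge K^{-i}A\quad\text{for }U\in\cU^{(i)}.
\end{equation}
Begin with $G^{(0)}=G^m$ and $\cU^{(0)}=\cU_{m+1}$.

If $\vr_{i+1}>\rho_{m+1}$, stop. Otherwise apply Lemma \ref{ends} to $\cV_i$ and $\nu$, with
\[
\tau'=\tau_{i+1},\qquad h=K^{-i-1}A/A^{(i)},\qquad\nu_0=K^C\cE\tau_i^a.
\]
Fix a nonnegative Schwartz function of integral one with Fourier support in $[-1,1]$. Let $\psi_V(t)$ be the convolution of its dilate at scale $\tau_{i+1}$ with the indicator of the $K\tau_{i+1}$-neighborhood of $Z_V$. Then $0\le\psi_V\le1$. The function $1-\psi_V$ is negligible on $Z_V$, and $\psi_V$ is negligible at distance more than $2K\tau_{i+1}$ from $Z_V$. Split
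\[
G^{(i)}=\sum_Vc_V\psi_V\varphi_V+\sum_Vc_V(1-\psi_V)\varphi_V=G^{\rm near}+G^{\rm far}.
\]

\emph{The near case.} Suppose that the $U\in\cU^{(i)}$ with $|G^{\rm near}_{J_U}(z_U)|\ge\frac12K^{-i}A$ carry at least half of $\|\cU^{(i)}\|$. Multiplication by $\psi_V$ changes only the time frequency, and by at most $1/\tau_{i+1}$. So for $|J|=\vr_{i+1}$, the function $G^{\rm near}_J$ has Fourier support in $\Omega_J$. Expand it by \eqref{expand}, and select $G^{(i+1)}$ and $\cU^{(i+1)}$ satisfying \eqref{state}.

At each time $t\in K^{-1}\tau_{i+1}\Z$, apply the fixed-time part of Lemma \ref{count} with the coefficients $c_V\psi_V(t)$, omitting the negligible ones. Each $V$ occurs for at most $K^C$ such times. Hence, with $e=e_m$,
\begin{equation}\label{near}
\#\cV_{i+1}\le K^CK_1^e\Big(\frac{A^{(i)}}{A^{(i+1)}}\Big)^{2e}\Big(\frac{W^{(i+1)}}{W^{(i)}}\Big)^{e-1}\#\cV_i .
\end{equation}
The inequalities \eqref{simple} also hold for this step. We continue the construction.

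\emph{The far case.} Otherwise we stop. Now the $U$ with $|G^{\rm far}_{J_U}(z_U)|\ge\frac12K^{-i}A$ carry at least half of $\|\cU^{(i)}\|$. By Lemma \ref{ends}(ii), the packets outside $\cV(t_U)$ contribute $O(hA^{(i)})=O(K^{-i-1}A)$ to this value. So these $U$ satisfy
\begin{equation}\label{far}
\Big|\sum_{V\in\cV(t_U),\,J_V\subset J_U}c_V(1-\psi_V(t_U))\varphi_V(z_U)\Big|\ge\tfrac14K^{-i}A .
\end{equation}

The construction stops at some $i=O(1/\eps)$, so that $K^{Ci}\le R^{C\eps}$. Put
\[
M'=\frac{A^{(i)}}{A_m},\qquad M''=\frac A{A^{(i)}},\qquad Y'=\frac{\vr_i}{\rho_mM'},\qquad Y''=\frac{\rho_{m+1}}{\vr_iM''},\qquad X'=\frac{\#\cV_i}{M''}.
\]
Then $M'M''=M_m$ and $Y'Y''=Y_m$. Use \eqref{simple} for all the near steps, and for the passage from $\cV_i$ to $\cU^{(i)}$. With \eqref{coherent}, this gives $1\la A^{(i)}/W^{(i)}\la1$, and $1\la M',M'',Y',Y''$. The product of the inequalities \eqref{near} telescopes, and gives
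\begin{equation}\label{Xprime}
X'\la(Y')^{e_m}\,\#\cU_m/M_m .
\end{equation}

Put $Q=\cE\tau_i^aX'(Y'')^{e_m}$. We have the three estimates
\begin{align*}
\|\cU_{m+1}\|&\la Q,\\
\|\cU_{m+1}\|&\la Q\,(M'')^{-ma}(Y'')^{m(1-a)},\\
\|\cU_{m+1}\|&\la Q\,\big(X'/(M'')^m\big)^{1/(m-1)}.
\end{align*}
The first two follow from \eqref{state} by the fixed-time and space-time parts of Lemma \ref{count}, respectively. In the far case, the third follows from \eqref{far}, the fixed-time part of Lemma \ref{count}, and Lemma \ref{ends}(i). If we stopped because $\vr_{i+1}>\rho_{m+1}$, then $M''\la1\la X'$, and the third follows from the first.

Take the geometric mean with the weights $1-\vt-(m-1)\lambda$, $\vt$ and $(m-1)\lambda$. Insert \eqref{Xprime} and $\tau_i=\tau(\rho_m)(M'Y')^{-m}$. The result is
\begin{multline*}
\|\cU_{m+1}\|\la\cE\tau(\rho_m)^a\Big(\frac{\#\cU_m}{M_m}\Big)^{1+\lambda}Y_m^{e_m}\\
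\times(M')^{-ma}(Y')^{\lambda e_m-ma}(M'')^{-m(\lambda+\vt a)}(Y'')^{m\vt(1-a)}.
\end{multline*}
Since $\lambda+\vt a\le a$ and $\lambda e_m\le ma$, the lemma follows.
\end{proof}

\subsection{Choice of the parameters}
By \eqref{ST},
\[
\frac{\#\cU_m}{M_m}\la X\prod_{j<m}Y_j^{e_{j+1}}\prod_{j>m}M_j.
\]
Combine this with Lemma \ref{transition}, and with \eqref{FT} for $j>m$. We obtain
\begin{multline*}
\|\cU_{d+1}\|\la\cE X^{1+\lambda}\Big(\prod_{j<m}M_j^{-ja}Y_j^{e_j+j(1-a)+\lambda e_{j+1}}\Big)\\
\times M_m^{-m(\lambda+\vt a)}Y_m^{e_m+m\vt(1-a)}\prod_{j>m}M_j^\lambda Y_j^{e_j}.
\end{multline*}
In case (B),
\[
h_j=re_{j-1}-ja,\qquad g_j=q-j(1+a)+\tfrac12j(j-3)\omega .
\]
Note that $h_j\ge-ja$, and that $h_j$ is nondecreasing in $j$. By \eqref{large} and \eqref{gpos}, we obtain \eqref{goal} once we find $m,\vt,\lambda$ as in Lemma \ref{transition} with $\lambda\le\omega$ and
\begin{equation}\label{params}
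\begin{aligned}
&g_j\ge j(1-a)+\lambda e_{j+1}&&\text{for }2\le j<m,\\
&g_m\ge m\vt(1-a),\quad h_m\ge-m(\lambda+\vt a),\\
&h_{m+1}\ge\lambda&&\text{if }m<d.
\end{aligned}
\end{equation}
We distinguish three cases, using \eqref{range} and \eqref{gpos} throughout.

\emph{Case 1: $a\le r/3$.} Then $a\le1/2$. Take
\[
m=2,\qquad\vt=\min\Big(1,\frac{g_2}{2-2a}\Big),\qquad\lambda=(1-\vt)a.
\]
The hypotheses of Lemma \ref{transition} and the second line of \eqref{params} hold. It remains to check $\lambda\le\min(\omega,h_3)$. This is clear if $\vt=1$. Otherwise
\[
\lambda=\frac{a}{2(1-a)}(3+r-q).
\]
From $g_3\ge0$ we get $3+r-q\le r-3a=h_3$, and hence $\lambda\le h_3$. If $d=3$, the inequality $\lambda\le\omega$ reduces to $a(1-3a)\le\omega(2-3a)$. This holds because $\omega\ge a/2$. If $d\ge4$, then $g_4\ge0$ gives $0<3+r-q\le3\omega-4a$. Thus $a\le1/4$ and $\lambda\le\omega/2$.\emph{Case 2: $r/3<a\le r/3+\omega$.} Take $m=3$, $\vt=0$ and $\lambda=a-r/3$. Then $\lambda\le a$ and $\lambda\le\omega\le1/2$. We have $h_3=-3\lambda$ and $g_3\ge0$. Moreover
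\[
g_2=g_3+2(1-a)+3\lambda,\qquad h_4=3r-4a\ge\tfrac53r-4\omega\ge\omega .
\]
So \eqref{params} holds.

\emph{Case 3: $a>r/3+\omega$.} By \eqref{range}, this forces $d\ge4$. Take $(\vt,\lambda)=(1,0)$. For $j=2,3,4$, the inequality $g_j\ge j(1-a)$ reads $q\ge4+\omega$, $q\ge6$ and $q\ge8-2\omega$, respectively.

If $d=4$, then $a\le3\omega$ implies $\omega>1/5$, and so $q=4+4a-2\omega>6$. Also $h_4\ge3r-12\omega\ge0$. Thus $m=3$ works.

If $d\ge5$, then $g_5\ge0$ gives $q\ge5+5(a-\omega)>6$. When $a\le3r/4$, again $m=3$ works. When $a>3r/4$, the same inequality gives $q-8+2\omega\ge5a-3r>0$. Since $h_5=6r-5a>0$, we may take $m=4$.

This proves \eqref{goal}, and with it Proposition \ref{key}. \qed

\section{Sparse bounds}\label{sec:sparse}

\begin{lem}\label{global}
For every nonempty $E\subset(0,\infty)$, the operator $M_E$ is bounded on $L^p$ for $p>p_E$.
\end{lem}

\begin{proof}
This is a standard consequence of \eqref{gain}; for $p<2$ we use the argument of \cite{NSW}. Assume $p<\infty$. It suffices to bound $\mathcal N=\|M_{E'}\|_{L^p\to L^p}$ uniformly over finite sets $E'\subset E$.

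Let $M^j=M_{E'\cap[2^j,2^{j+1}]}$, and let $\Delta_l$ be smooth Littlewood--Paley projections to $|\xi|\approx2^l$. Then $M_{E'}f$ is bounded by a multiple of the Hardy--Littlewood maximal function of $f$, plus
\[
\sum_{k\ge1}\sup_jM^j\Delta_{k-j}f.
\]
By \eqref{gain} and scaling, the operator $(f_j)\mapsto(M^j\Delta_{k-j}f_j)$ has norm $O(2^{-ck})$ on $L^p(\ell^p)$. For $p\ge2$ this suffices, since $\sum_l\|\Delta_lf\|_p^p\lc\|f\|_p^p$.

By positivity, the same operator has norm $O(\mathcal N)$ on $L^p(\ell^\infty)$. For $p<2$, interpolation gives the norm $O(2^{-ckp/2}\mathcal N^{1-p/2})$ on $L^p(\ell^2)$. Littlewood--Paley theory now yields $\mathcal N\lc1+\mathcal N^{1-p/2}$. As $\mathcal N$ is finite, $\mathcal N\lc1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
We use \cite[Theorem 1.4]{BRS}. It concerns the maximal operator generated by a distribution with compact support in $\R^d\setminus\{0\}$, and assumes that \eqref{gain} holds for one pair of equal exponents. Let $\mathcal L$ be the set of $(1/p,1/q)$ for which
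\[
\|M_E\|_{L^p\to L^{p,\infty}}+\|M_E\|_{L^{q,1}\to L^q}+\sup_j\|M_{E_j}\|_{L^p\to L^q}<\infty .
\]
For $1<p<q<\infty$, that theorem gives a sparse $(p,q')$ bound in the interior of $\mathcal L$, and excludes one outside $\mathcal L$.

Its hypotheses hold here. By Proposition \ref{nec}, $\mathcal L\subset\cT(E)$. In the other direction, \eqref{cond} implies
\[
q\ge d\beta+\tfrac{d(d+1)}2\omega\ge d\beta r,\qquad q\ge1+\beta+d\omega\ge(1+\beta)r .
\]
Hence $q>p>p_E$ in the interior of $\cT(E)$. Lemma \ref{global} and the uniform local bounds of \S\ref{sec:main} now show that this interior is contained in $\mathcal L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHRS} T. Anderson, K. Hughes, J. Roos and A. Seeger, \emph{$L^p\to L^q$ bounds for spherical maximal operators}, Math. Z. 297 (2021).

\bibitem{BDH} D. Beltran, J. Duncan and J. Hickman, \emph{Off-diagonal estimates for the helical maximal function}, arXiv:2305.17133.

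\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, arXiv:2102.08272.

\bibitem{BH} D. Beltran and J. Hickman, \emph{A counterexample for local smoothing for averages over curves}, arXiv:2505.07788.

\bibitem{BRRS} D. Beltran, J. Roos, A. Rutar and A. Seeger, \emph{A fractal local smoothing problem for the wave equation}, Bull. Lond. Math. Soc. 57 (2025).

\bibitem{BRS} D. Beltran, J. Roos and A. Seeger, \emph{Multi-scale sparse domination}, Mem. Amer. Math. Soc. 298 (2024); arXiv:2009.00227.

\bibitem{BRS2} D. Beltran, J. Roos and A. Seeger, \emph{Spherical maximal operators with fractal sets of dilations on radial functions}, arXiv:2412.09390.

\bibitem{BFP} F. Bernicot, D. Frey and S. Petermichl, \emph{Sharp weighted norm estimates beyond Calder\'on--Zygmund theory}, Anal. PDE 9 (2016).

\bibitem{Bou} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986).

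\bibitem{Bou2} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. 1 (1991).

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).

\bibitem{CLPY} A. Carbery, Z. K. Li, Y. Pang and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.

\bibitem{Chr} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998), no. 19.

\bibitem{GGGHMW} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague and H. Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv:2207.13844.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, arXiv:2211.09508.

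\bibitem{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.

\bibitem{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

\bibitem{GGPRY} P. T. Gressman, S. Guo, L. B. Pierce, J. Roos and P.-L. Yung, \emph{Reversing a philosophy: from counting to square functions and decoupling}, J. Geom. Anal. 31 (2021).

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021).

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).

\bibitem{KLO1} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. 228 (2022).

\bibitem{KLO2} H. Ko, S. Lee and S. Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi 11 (2023).

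\bibitem{Lac} M. T. Lacey, \emph{Sparse bounds for spherical maximal functions}, J. Anal. Math. 139 (2019).

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978).

\bibitem{Obe} D. M. Oberlin, \emph{Convolution estimates for some measures on curves}, Proc. Amer. Math. Soc. 99 (1987).

\bibitem{OW} C. Oh and J. Woo, \emph{Improved $L^p$ bounds for the helical maximal function in dimensions $n\ge5$}, arXiv:2609.17466.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem{RS} J. Roos and A. Seeger, \emph{Spherical maximal functions and fractal dimensions of dilation sets}, Amer. J. Math. 145 (2023).

\bibitem{Sch} W. Schlag, \emph{A generalization of Bourgain's circular maximal theorem}, J. Amer. Math. Soc. 10 (1997).

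\bibitem{SWW} A. Seeger, S. Wainger and J. Wright, \emph{Pointwise convergence of spherical means}, Math. Proc. Cambridge Philos. Soc. 118 (1995).

\bibitem{Wol} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).

\end{thebibliography}

\end{document}
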